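\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

\title[Relations among the Hopf classes]
{The relations among the Hopf classes in the cohomology of the Steenrod algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the subalgebra of the cohomology of the mod $2$ Steenrod
algebra generated by the classes $h_i$, in all stems and filtrations.
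The six classical families of relations are complete, and there is an
explicit monomial basis. The main tool is a chain homotopy that exists
over the perfect closure of the dual Steenrod algebra. We also show that
multiplication by $h_i$ is injective in all positive stems less than
$2^{i-2}$, which is half of the range conjectured by Davis.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ext$ be the cohomology of the mod $2$ Steenrod algebra, that is,
the $E_2$-term of the Adams spectral sequence for the sphere. Its first
line is spanned by the Hopf classes $h_i \in \Ext^{1,2^i}$. They satisfy
the following relations, which go back to Adams \cite{A1} and
Novikov \cite{N}:
\begin{align*}
&\text{(R1)} & h_i h_{i+1} &= 0, &
&\text{(R2)} & h_i^2 h_{i+2} &= h_{i+1}^3 && (i \geq 0), \\
&\text{(R3)} & h_i h_{i+2}^2 &= 0, &
&\text{(R4)} & h_i^2 h_{i+3}^2 &= 0 && (i \geq 0), \\
&\text{(R5)} & h_0^{2^i} h_{i+1} &= 0, &
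&\text{(R6)} & h_0^{2^i} h_{i+2}^2 &= 0 && (i \geq 2).
\end{align*}
In this article we prove that there are no others. Throughout, the
\emph{degree} of an element of $\Ext^{s,t}$ is $t$, its
\emph{filtration} is $s$, and its \emph{stem} is $t-s$.

\begin{defn}
Admissible monomials in the $h_i$ are defined recursively.
\begin{enumerate}
\item
$h_0^a$ is admissible for all $a \geq 0$.
\item
If $i \geq 1$, $1 \leq e \leq 3$, and $m$ is admissible of degree
less than $2^{i-e}$, then $m h_i^e$ is admissible.
\end{enumerate}
\end{defn}

\begin{thm}
\label{thm:main}
The subalgebra of $\Ext$ generated by the $h_i$ is the quotient of
$\F_2[h_0,h_1,\ldots]$ by the relations \textup{(R1)--(R6)}. The
admissible monomials form a basis for it.
\end{thm}

The completeness of the relations was known through filtration $3$ by
Adams \cite{A1} and Wang \cite{W}, and through filtration $5$ by the
lambda algebra calculations of Lin \cite{L} and Chen \cite{C}. Those
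calculations proceed one filtration at a time. To our knowledge, the
general case has remained open.

The closest earlier result that applies in every filtration is due to
Davis. He conjectured that $\alpha h_i \neq 0$ for every non-zero
$\alpha$ in a stem $n$ with $0 < n < 2^{i-1}-1$
\cite[Conjecture 1.1]{D}. He proved that $\alpha h_i \neq 0$ when
$4 \leq n \leq 2^j$ and $i \geq 2j+1$ \cite[Theorem 1.2]{D}, which
covers stems up to roughly $2^{i/2}$. Our arguments give the following
two results in this direction.

\begin{thm}
\label{thm:linear}
Multiplication by $h_i$ is injective on $\Ext^{s,t}$ if $3t-s<2^i$. In
particular, it is injective if $0 < t-s < 2^{i-2}$.
\end{thm}

\begin{thm}
\label{thm:stable}
Let $1 \leq e \leq 3$ and $t < 2^{i-e}$. If $\alpha \in \Ext^{s,t}$ is
not annihilated by any power of $\Sq^0$, then neither is
$\alpha h_i^e$.
\end{thm}

The bound in Theorem \ref{thm:stable} is sharp, because
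$h_{i-e} h_i^e = 0$. Theorem \ref{thm:linear} falls short of Davis's
conjecture by one in the subscript. We do not prove that conjecture in
general.

We quote the relations (R1)--(R3), the Adams vanishing line, and the
formal properties of squaring operations on $\Ext$. Beyond these, the
proofs of the three theorems are calculations with explicit cochains.
No spectral sequence or machine computation is involved.

\subsection{Outline}

Section \ref{sctn:found} describes cobar cochains as functions on a
group. It also introduces groups $H(k)$, defined over the perfect closure
of the dual Steenrod algebra, such that $H(0)$ is $\Ext$ with $\Sq^0$
inverted.

Section \ref{sctn:conj} makes two uses of the homotopy that is associated
to conjugation in a group. The first proves Theorem \ref{thm:linear}. The
second turns a relation in $\Ext$ that involves $h_0^a$ into a relation
in $H(2a)$ that does not involve $h_0$.

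Section \ref{sctn:local} contains the central argument. We show that
$h_i$, $h_i^2$, and $h_i^3$ act injectively on $H(k)$ in the ranges that
we need. Section \ref{sctn:basis} deduces Theorem \ref{thm:main} and its
$\C$-motivic analogue. Section \ref{sctn:table} has a table of the
resulting $h_0$-towers.

\subsection{Some examples}

The following illustrations are not used in the proofs.

\begin{ex}
The monomial $h_0 h_4^3 h_7 h_{10}^2$ is admissible, because $1<2$,
$49<64$, and $177<256$. So it is non-zero in the $2218$-stem. Theorem
\ref{thm:linear} does not apply to the product $h_0 h_4^3 \cdot h_7$,
since $3 \cdot 49 - 4 > 128$. Products of this kind require the sharper
methods of Section \ref{sctn:local}.
\end{ex}

\begin{ex}
Theorem \ref{thm:main} says more than that certain products are non-zero.
For instance, $h_2 h_6^2 h_{10}^2 h_{14}^2$ and $h_0^4 h_7 h_{11} h_{15}$
have the same degree and filtration. Both are admissible, so they are
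linearly independent.
\end{ex}

\begin{ex}
Davis's conjecture holds when $\alpha$ is a polynomial in the Hopf
classes. If $\alpha$ has degree less than $2^{i-1}$, then multiplication
by $h_i$ takes the admissible monomials in $\alpha$ to distinct
admissible monomials. The only other admissible monomials in the
conjectured range of stems are $h_0^a h_{i-2}^2$ with $a<2^{i-4}$. For
these, the product $h_0^a h_{i-1}^3$ is again admissible.
\end{ex}

\section{Foundations}
\label{sctn:found}

We fix the following notation.
\begin{enumerate}
\item
$A_* = \F_2[\xi_1,\xi_2,\ldots]$ is the dual Steenrod algebra, where
$\xi_n$ has degree $2^n-1$, and $\xi_0=1$.
\item
$\D$ is the set of non-negative dyadic rationals. The \emph{digits} of an
element of $\D$ are the powers of $2$ in its finite binary expansion.
\item
$\widehat{A}_*$ is the perfect closure of $A_*$. Its elements are finite
sums of monomials in the $\xi_n$ with exponents in $\D$.
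\item
$Q = 2^i$, whenever a subscript $i$ has been fixed.
\end{enumerate}

\subsection{Cochains}

For a commutative $\F_2$-algebra $R$, let $G(R)$ be the group of power
series
\[
g = 1 + \xi_1 F + \xi_2 F^2 + \cdots
\]
with coefficients in $R$, multiplied according to the rule $Fr = r^2F$.
Thus
\[
\xi_n(gg') = \sum_{j} \xi_j(g)\, \xi_{n-j}(g')^{2^j}.
\]
This is Milnor's coproduct on $A_*$ \cite{Mi}, up to the order of the
factors, which does not affect cohomology. We write
\[
\ell_u = 1+uF, \qquad\text{so that}\qquad
\ell_u^{-1} = \sum_{j \geq 0} u^{2^j-1}F^j.
\]
The variables $u$ and $v$ always have degree $1$.

Let $C^s = A_*^{\otimes (s+1)}$, regarded as the ring of functions
$f(g_0,\ldots,g_s)$ on $G^{s+1}$. The formulas
\begin{align*}
(df)(g_0,\ldots,g_{s+1}) &=
  \sum_j f(g_0,\ldots,\widehat{g_j},\ldots,g_{s+1}), \\
(f f')(g_0,\ldots,g_{s+s'}) &= f(g_0,\ldots,g_s)\, f'(g_s,\ldots,g_{s+s'})
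\end{align*}
make $C$ a differential graded algebra. A cochain is \emph{invariant} if
$f(gg_0,\ldots,gg_s)=f(g_0,\ldots,g_s)$. The invariant cochains are the
polynomials in the coordinates of the elements
$\gamma_j = g_{j-1}^{-1}g_j$. They form the unreduced cobar complex, so
their cohomology is $\Ext$. The class $h_i$ is represented by
\[
h_i(g_0,g_1) = \bigl(\xi_1(g_0)+\xi_1(g_1)\bigr)^{2^i}.
\]
This is the coboundary of the non-invariant cochain $\xi_1^{2^i}$.

Define $\widehat{C} \supset C$ in the same way, using $\widehat{A}_*$.
Its elements are functions on $G(R)^{s+1}$ for perfect $R$, and their
degrees lie in $\D$. The cochain $h_i$ is defined in $\widehat{C}$ for
all integers $i$.

\begin{defn}
A cochain $f$ in $\widehat{C}^s$ has level at most $k$ if
\begin{equation}
\label{eq:level}
f(\ell_v g_0,\ldots,\ell_v g_s) =
\sum_{m \in \D,\ m \leq k} v^m f_m(g_0,\ldots,g_s)
\end{equation}
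for some cochains $f_m$. These cochains form a subcomplex, and
$H(k)^{s,t}$ is its cohomology in filtration $s$ and degree $t$.
\end{defn}

If $f$ has degree $t$, then $f_m$ has degree $t-m$. Invariant cochains
have level $0$, and multiplication by them does not raise the level. So
$H(k)$ is a right module over $H(0)$, and there are maps
$\Ext \to H(0) \to H(k)$.

\begin{lemma}
\label{lem:H0}
The ring $H(0)$ is the colimit of $\Ext$ under iteration of $\Sq^0$.
\end{lemma}

\begin{proof}
Over $\overline{\F}_2$, a polynomial in $F$ with constant term $1$ is a
product of elements $\ell_v$. Indeed, it is divisible on the right by
$\ell_{1/y}$ for any non-zero root $y$ of the corresponding additive
polynomial. A cochain involves only finitely many $\xi_n$, and it is
determined by its values on $\overline{\F}_2$-points. So a cochain of
level $0$ is invariant.

The invariant cochains of $\widehat{C}$ are the colimit of those of $C$
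under the Frobenius map, and the Frobenius map induces $\Sq^0$
\cite[Proposition 11.10]{Ma}.
\end{proof}

This ring is the cohomology of the complete Steenrod algebra of Arnon
\cite{Ar}; see Palmieri \cite{Pa}.

\subsection{Prism operators}

Let $T_0,\ldots,T_a$ be functions that take an element $g$ of $G(R)$ to
an element $T_b g$ of $G(R')$, for some extension $R'$ of $R$. For a
cochain $f$ of filtration $s+a$, put
\[
(P_{0 \cdots a} f)(g_0,\ldots,g_s) =
\sum f(T_{b_0} g_{j_0}, \ldots, T_{b_{s+a}} g_{j_{s+a}}).
\]
The sum is over the lattice paths $(j_0,b_0),\ldots,(j_{s+a},b_{s+a})$
from $(0,0)$ to $(s,a)$. Each step is either \emph{horizontal}, raising
$j$ by one, or \emph{vertical}, raising $b$ by one. The operator is zero
in filtrations less than $a$. We use the same notation for a subsequence
of the $T_b$. Since the shuffle map is a chain map, we have
\begin{equation}
\label{eq:prism}
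d P_{0 \cdots a} + P_{0 \cdots a} d =
\sum_{b=0}^a P_{0 \cdots \widehat{b} \cdots a}
\qquad (a \geq 1).
\end{equation}
We call the terms on the right the \emph{faces}. Each argument below
applies a linear functional to \eqref{eq:prism} that annihilates all of
the faces.

\section{Computing with conjugation}
\label{sctn:conj}

This section takes place in $C$, so no fractional exponents occur.

\subsection{Multiplication by $h_i$}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We may assume that $s \leq t$, so $t<Q$. Let $x$ be a cocycle of the
reduced cobar complex in filtration $s$ and degree $t$, and suppose that
$x h_i = dz$ in that complex. Then $z$ has degree $Q+t$, and each of its
monomials involves each of $\gamma_1,\ldots,\gamma_s$.

Take $T_0 g = g$ and $T_1 g = g\ell_u$. The operator $P_{01}$ preserves
invariant cochains, and
\[
P_{01}(x h_i) = u^Q x + (P_{01}x) h_i.
\]
The coefficient of $u^Q$ in this expression is $x$, because $t<Q$. By
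\eqref{eq:prism}, it is enough to show that $u^Q$ does not occur in
$P_0 z$ or in $P_1 z$. This is clear for $P_0 z = z$.

The cochain $P_1 z$ is obtained from $z$ by replacing each $\gamma_j$
with $\ell_u^{-1}\gamma_j\ell_u$. For $\gamma = \sum \xi_m F^m$, we have
\[
\ell_u^{-1}\gamma\ell_u = 1 + \ell_u^{-1}
\sum_{m \geq 1} \bigl( \xi_m F^m + \xi_m u^{2^m} F^{m+1} \bigr).
\]
So each coordinate of $\ell_u^{-1}\gamma\ell_u$ is a sum of terms
$u^b \xi_m^{2^j}$ with $m \geq 1$ and $b \leq 2^j(2^m+1)-1$. If $r$ is
the degree of $\xi_m^{2^j}$, then $b \leq 3r-1$. A monomial of $P_1 z$ is
a product of at least $s$ such terms. If its exponent of $u$ were $Q$,
then the numbers $r$ would add up to $t$. This gives $Q \leq 3t-s$,
contrary to hypothesis.

For the last statement, let $n=t-s$. The Adams vanishing line \cite{A2}
says that $\Ext^{s,t}=0$ if $0<n<2s-3$. In the remaining bidegrees with
$0<n<2^{i-2}$, we have $3t-s = 3n+2s \leq 4n+3 < 2^i$.
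\end{proof}

\subsection{Powers of $h_0$}

Since $\Sq^0 (h_0^4) = h_1^4 = 0$, the map $\Ext \to H(0)$ destroys long
$h_0$-towers. The next result recovers them by means of the level.

\begin{prop}
\label{prop:h0}
Let $y_0,\ldots,y_a$ be polynomials in $h_1,h_2,\ldots$ such that
$\sum_{b \leq a} y_b h_0^b$ is homogeneous in degree and filtration. If
this sum is zero in $\Ext$, then $y_a$ is zero in $H(2a)$.
\end{prop}

\begin{proof}
We may assume that $a \geq 1$. Adjoin variables
$\epsilon_1,\ldots,\epsilon_a$ with $\epsilon_b^2=0$. If $\epsilon$ and
$\epsilon'$ have square zero, then
\begin{equation}
\label{eq:eps}
\ell_\epsilon \ell_{\epsilon'} = \ell_{\epsilon+\epsilon'},
\qquad
\ell_\epsilon \ell_v = \ell_v (1+\epsilon F+\epsilon v^2F^2).
\end{equation}
Take $T_b g = \ell_{\epsilon_1+\cdots+\epsilon_b}\, g$. For an invariant
cochain $f$, let $\Phi f$ be the coefficient of
$\epsilon_1\cdots\epsilon_a$ in $P_{0\cdots a}f$.

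The face that omits $T_a$ does not involve $\epsilon_a$. The face that
omits $T_0$ does not involve $\epsilon_1$, because $f$ is invariant. For
$0<b<a$, the face that omits $T_b$ involves $\epsilon_b$ and
$\epsilon_{b+1}$ only through their sum. This sum has square zero, so the
product $\epsilon_b\epsilon_{b+1}$ does not occur. Hence $\Phi$ commutes
with $d$.

Next replace each $g_j$ by $\ell_v g_j$ in $P_{0\cdots a}f$. By
\eqref{eq:eps} and the invariance of $f$, the result involves $v$ only
through the products $\epsilon_b v^2$. So $\Phi f$ has level at most
$2a$, and $\Phi$ induces a map $\Ext \to H(2a)$.

On the vertical step from $T_{b-1}$ to $T_b$, the cochain $h_j$ has the
value $\epsilon_b^{2^j}$. This is zero unless $j=0$. Every path has $a$
vertical steps, so $\Phi(y_b h_0^b)=0$ for $b<a$. For $b=a$, only the
path that ends with all of its vertical steps contributes, and
$\Phi(y_a h_0^a)=y_a$.
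\end{proof}

\section{$\Sq^0$-local cohomology}
\label{sctn:local}

\begin{thm}
\label{thm:local}
Let $x \in H(k)^{s,t}$ and $x' \in H(k)^{s+1,t}$, and let $Q=2^i$.
\begin{enumerate}
\item
Suppose that $t+k<Q$ and $t<3Q/4$. If $xh_i=0$, then $x$ is a multiple
of $h_{i-1}$.
\item
Suppose that $2t+k<Q/4$. If $xh_{i-1}^2+x'h_i=0$, then $x=0$ and $x'=0$.
\end{enumerate}
\end{thm}

The proof takes up the rest of this section. We first record what it says
about powers of $h_i$.

\begin{cor}
\label{cor:powers}
For $1 \leq e \leq 3$, multiplication by $h_i^e$ is injective on
$H(k)^{s,t}$ if $2t+k<2^{i-e+1}$.
\end{cor}

\begin{proof}
For $e=1$, use part (1) and note that there are no non-zero multiples of
$h_{i-1}$ in degree $t<2^{i-1}$. For $e=2$, use part (2) with $i+1$ in
place of $i$.

Let $e=3$, and suppose that $xh_i^3=0$. Then
$(xh_{i-1}^2)h_{i+1}=0$ by (R2). The element $xh_{i-1}^2$ has degree
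$2^i+t$, so part (1) applies to it with $i+1$ in place of $i$. Thus
$xh_{i-1}^2 = x'h_i$ for some $x'$, and $x=0$ by part (2).
\end{proof}

By Lemma \ref{lem:H0}, Theorem \ref{thm:stable} is the case $k=0$.

\subsection{The adjoint}
\label{subsctn:adjoint}

We improve on the function $g \mapsto g\ell_u$ of Section \ref{sctn:conj}
by letting $u$ depend on $g$. Define
\[
g^\dagger = \sum_{n \geq 0} \bigl(\xi_n(g)\, u\bigr)^{1/2^n}
= u + (\xi_1u)^{1/2} + (\xi_2u)^{1/4} + \cdots.
\]
This series is homogeneous of degree $1$. It is the adjoint of $g$,
evaluated at $u$. The adjoint is due to Ore \cite{O} for additive
polynomials, and it was studied by Poonen \cite{Po} for additive power
series.

The infinite sum is interpreted as follows. For a perfect ring $R$, let
$R\langle u\rangle$ consist of the formal sums $\sum_{n \in \D}c_nu^n$ in
which the exponents that occur are bounded and have a bounded number of
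digits. A given number can be written as a sum of at most $N$ powers of
$2$ in only finitely many ways. So multiplication is well-defined, and
$R\langle u\rangle$ is a perfect ring. For the same reason, the
substitution
\begin{equation}
\label{eq:subst}
u \longmapsto u+(uv)^{1/2}
\end{equation}
is a well-defined ring homomorphism, once all $2$-power roots of $v$ are
adjoined to $R$. It takes $u^n$ to $\sum u^{c+b}v^b$, summed over the
decompositions $n=c+2b$ in which $c$ and $2b$ have no common digit. Since
$\xi_n(\ell_vg)=\xi_n+v\xi_{n-1}^2$, it takes $g^\dagger$ to
$(\ell_vg)^\dagger$.

We also adjoin a scalar $Y$ of degree $0$, together with its $2$-power
roots, and we put $X=1+Y$. We will use two prism operators:
\begin{enumerate}
\item[(a)]
$P=P_{01}$, where $T_0g=g$ and $T_1g=g\ell_{g^\dagger}$;
\item[(b)]
$P=P_{012}$, where $T_0g=g$, $T_1g=g\ell_{Xg^\dagger}$, and
$T_2g=g\ell_{Xg^\dagger}\ell_{Yg^\dagger}$.
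\end{enumerate}
In both cases, write $P^{(n)}f$ for the coefficient of $u^n$ in $Pf$.
This is a cochain, with coefficients involving $Y$ in case (b). The
operator $P^{(n)}$ lowers degree by $n$.

\begin{lemma}
\label{lem:level}
Let $f$ be a homogeneous cochain of level at most $k$.
\begin{enumerate}
\item
If $n$ is a multiple of $2^r$ and $P^{(n)}f$ has degree less than
$2^{r-1}$, then $P^{(n)}f$ has level at most $k$.
\item
If $P^{(Q)}f$ has degree less than $3Q/4$, then
$P^{(Q)}f+(P^{(3Q/2)}f)\,\xi_1^{Q/2}$ has level at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $T_j(\ell_vg)$ is obtained from $\ell_vT_j(g)$ by the substitution
\eqref{eq:subst}. In the notation of \eqref{eq:level}, this gives
\begin{equation}
\label{eq:equiv}
(P^{(n)}f)(\ell_vg_0,\ldots,\ell_vg_s)=
\sum_{m \leq k}\ \sum_b v^{m+b}\,(P^{(n+b)}f_m)(g_0,\ldots,g_s),
\end{equation}
where $0 \leq b \leq n$ and the numbers $2b$ and $n-b$ have no common
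digit. A term vanishes if $b$ exceeds the degree of $P^{(n)}f$.

Suppose that $n$ is a multiple of $2^r$ and that $0<b<2^r$. Let $2^p$ be
the lowest digit of $b$. For $p<q<r$, the digit $2^q$ occurs in exactly
one of $b$ and $n-b$. If $2^{q-1}$ occurs in $b$, then $2^q$ occurs in
$2b$, hence not in $n-b$, hence in $b$. Therefore $b=2^r-2^p$.

Under the hypothesis of (1), it follows that only $b=0$ contributes.
Under the hypothesis of (2), the values that contribute for $n=Q$ are
$b=0$ and $b=Q/2$, while only $b=0$ contributes for $n=3Q/2$. Since
$\xi_1(\ell_vg)^{Q/2}=\xi_1(g)^{Q/2}+v^{Q/2}$, the terms with $b=Q/2$
cancel in the given sum.
\end{proof}

To estimate the faces, we measure how far $T_1g$ is from $\ell_u$ in case
(a), and from $\ell_{Xu}$ in case (b). If $c$ is a monomial in the
coordinates of the $g_j$, define the \emph{weight} of $u^nY^rc$ to be
$n-r-2\deg c$. A series has weight at most $w$ if all of its monomials
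do. The series of weight at most $0$ form a perfect subring.

\begin{lemma}
\label{lem:estimate}
\mbox{}
\begin{enumerate}
\item
The exponents of $u$ in $\xi_n(\ell_u^{-1}g\,\ell_{g^\dagger})$ are at
most $(2^n-1)/2$.
\item
Each $\xi_n(\ell_{Xu}^{-1}\,g\,\ell_{Xg^\dagger})$ has weight at most
$0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $\mu$ and $\nu$, let $\alpha_n=\xi_n(\ell_\mu^{-1}g\ell_\nu)$.
Multiplying on the left by $\ell_\mu$ gives the recursion
\[
\alpha_n=\xi_n+\xi_{n-1}\nu^{2^{n-1}}+\mu\alpha_{n-1}^2.
\]
Put $U_n=\sum_{m=0}^n(\xi_m\mu)^{1/2^m}$. Then
$\mu\xi_n=(U_n+U_{n-1})^{2^n}$, and induction on $n \geq 1$ shows that
\begin{equation}
\label{eq:alpha}
\mu\alpha_n=\bigl(U_n^2+U_{n-1}\nu\bigr)^{2^{n-1}}.
\end{equation}

For (1), take $\mu=u$ and $\nu=g^\dagger$. The exponents of $u$ in
$E_n=\nu+U_n$ are at most $2^{-n-1}$, and
\[
U_n^2+U_{n-1}\nu=E_n^2+E_{n-1}\nu.
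\]
The exponents in this expression are at most $1+2^{-n}$. So the exponents
in $u\alpha_n$ are at most $2^{n-1}+1/2$, as required.

For (2), take $\mu=Xu$ and $\nu=Xg^\dagger$. The element
$\delta=(\xi_1u)^{1/2}$ has weight $-1/2$, and $(\xi_mu)^{1/2^m}$ has
weight less than $-1$ for $m \geq 2$. Thus
$\alpha_1=\xi_1+X(u+g^\dagger)$ has weight at most $-1/2$. Now let
$n \geq 2$. Both $Y^{1/2}\delta$ and $Y\delta$ have weight at most $-1$.
So each of $U_n$, $U_{n-1}$, and $\nu$ differs from $Xu+\delta$ by a
series of weight at most $-1$. Since $Xu+\delta$ has weight at most $1$,
the right side of \eqref{eq:alpha} has weight at most $0$. Multiplication
by $Xu$ raises the largest weight in each coefficient of a power of $u$
by exactly $1$, so $\alpha_n$ has weight at most $-1$.
\end{proof}

\subsection{The kernel of $h_i$}

Here $P$ is the operator (a) of Section \ref{subsctn:adjoint}.

\begin{proof}[Proof of Theorem \ref{thm:local}(1)]
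Let $f$ have degree $N$ and level at most $k$. Factor $\ell_u$ out of
each $T_1g_j$ on the left, and apply \eqref{eq:level} and Lemma
\ref{lem:estimate}(1). The term coming from $f_m$ has exponents of $u$ at
most $m+(N-m)/2$. So the exponents in $P_1f$ are at most $(N+k)/2$. The
other face $P_0f$ does not involve $u$. Therefore
\begin{equation}
\label{eq:commute}
dP^{(n)}f=P^{(n)}df \qquad\text{if } n>(N+k)/2.
\end{equation}

Represent $x$ by a cocycle of level at most $k$, and let $xh_i=dz$, where
$z$ has degree $Q+t$ and level at most $k$. Modulo terms whose
coefficients have degree at least $3Q/4$, both $(g^\dagger)^Q$ and
$\xi_1(T_1g)^Q$ are equal to $u^Q+u^{Q/2}\xi_1(g)^{Q/2}$. Sort the paths
according to whether the last step is vertical or horizontal. Modulo the
same terms, we obtain
\[
P(xh_i) \equiv u^Qx+u^{Q/2}\bigl(x\,\xi_1^{Q/2}+(Px)h_{i-1}\bigr).
\]
Since $t<3Q/4$, this implies that
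\[
P^{(Q)}(xh_i)=x+(P^{(Q/2)}x)h_{i-1}, \qquad P^{(3Q/2)}(xh_i)=0.
\]

Because $t+k<Q$, formula \eqref{eq:commute} applies to $x$ with $n=Q/2$,
and to $z$ with $n=Q$ and $n=3Q/2$. In particular, $P^{(Q/2)}x$ and
$P^{(3Q/2)}z$ are cocycles. They have degree $t-Q/2<Q/4$, so they have
level at most $k$ by Lemma \ref{lem:level}(1). Finally,
\[
d\bigl(P^{(Q)}z+(P^{(3Q/2)}z)\,\xi_1^{Q/2}\bigr)
=x+\bigl(P^{(Q/2)}x+P^{(3Q/2)}z\bigr)h_{i-1}.
\]
The cochain in parentheses on the left has level at most $k$ by Lemma
\ref{lem:level}(2). So $x$ is a multiple of $h_{i-1}$ in $H(k)$.
\end{proof}

\subsection{Squares}

The operator (b) has three faces. The next lemma supplies a functional in
the variable $Y$ that annihilates all of them. Put
$\sigma=XY^2=Y^2+Y^3$.

\begin{lemma}
\label{lem:functional}
Let $L \in \D$ be a power of $2$. Let $V$ be the subspace of
$\F_2[Y^{1/2^\infty}]$ spanned by the following elements, with exponents
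in $\D$:
\[
\sigma^b \ \ (b<3L/2), \qquad Y^r \ \ (r<L/2), \qquad Y^r \ \ (r>3L).
\]
There is a linear functional $\lambda$ on $\F_2[Y^{1/2^\infty}]$ such
that $\lambda(V)=0$ and $\lambda\bigl((XY)^{2L}\bigr)=1$.
\end{lemma}

\begin{proof}
Since $(XY)^{2L}=\sigma^L+Y^{3L}+Y^{4L}$, we must show that $Y^{3L}$ is
not in $V$. Suppose that it is. After applying a power of the Frobenius
map, we may assume that $L$ and all exponents are integers. Then
\begin{equation}
\label{eq:pade}
Y^{3L} \equiv q(\sigma)+p(Y) \pmod{Y^{3L+1}},
\end{equation}
for polynomials $q$ and $p$ with $\deg q<3L/2$ and $\deg p<L/2$.

We have $Z^3+Z^2+\sigma=(Z+Y)(Z^2+XZ+XY)$. By Hensel's lemma, the
quadratic factor has a root $Y'$ in $Y\F_2[[Y]]$. Put $w=Y+Y'$. Then
$w=(Y')^2/X$, so $Y' \equiv Y \pmod{Y^2}$ and $w$ has order exactly $2$.
The third root of the cubic is $1+w$, and hence
\[
YY'=w+w^2, \qquad \sigma=w(1+w)^2.
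\]

Substitution of $Y'$ for $Y$ fixes $\sigma$. So \eqref{eq:pade} implies
that $p(Y)+p(Y')$ is divisible by $Y^{3L+1}$. The power sums
$\pi_r=Y^r+(Y')^r$ satisfy $\pi_r=w\pi_{r-1}+(w+w^2)\pi_{r-2}$, so
$\pi_r$ is a polynomial in $w$ of degree at most $r$. If $p(Y)+p(Y')$
were non-zero, it would thus have order less than $L$. We conclude that
$p(Y)=p(Y')$.

Write $p=p_0+p_1Y+p_2Y^2$ with each $p_j$ in $\F_2[\sigma]$. Then
$p_1+p_2w=0$. But $w$ has degree $3$ over $\F_2(\sigma)$, so $p_1=p_2=0$.
The right side of \eqref{eq:pade} is therefore a polynomial in $\sigma$
of degree less than $3L/2$. Such a polynomial is zero or has order less
than $3L$, which contradicts \eqref{eq:pade}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(2)]
Let $L=Q/4$, so that $2t+k<L$. Let $P$ be the operator (b) of Section
\ref{subsctn:adjoint}, and let $\lambda$ be as in Lemma
\ref{lem:functional}. Choose cochains of level at most $k$ such that
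\[
xh_{i-1}^2+x'h_i=dz.
\]
Apply \eqref{eq:prism} to $z$, take the coefficient of $u^Q$, and apply
$\lambda$. Note that the coefficient of $u^Q$ has degree $t$. We examine
the three faces in turn.

The face $P_{01}z$ is a finite sum of terms
$c\prod_j(Xg_j^\dagger)^{n_j}$, where $c$ does not involve $u$ or $Y$,
and $n=\sum n_j$ is at most $Q+t$. Such a term contains $u^Q$ only if
$n \geq Q$. In that case, $X^n=(1+Y^Q)X^{n-Q}$ lies in $V$, because
$n-Q \leq t<L/2$.

For the face $P_{02}z$, observe that
\[
T_2g=g\bigl(1+g^\dagger F+\sigma(g^\dagger)^3F^2\bigr).
\]
So $Y$ occurs only through the powers $\sigma^b$ with
$3b \leq Q+t<9L/2$. These lie in $V$.

For the face $P_{12}z$, Lemma \ref{lem:estimate}(2) says that the
coordinates of $\ell_{Xu}^{-1}T_1g$ have weight at most $0$. The same
holds for $\ell_{Xu}^{-1}T_2g$, since $Yg^\dagger$ has weight at most
$0$. By \eqref{eq:level} with $v=Xu$, the face $P_{12}z$ has weight at
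most $k$. A monomial $u^QY^rc$ in it therefore has $r \geq Q-2t-k>3L$, so
$Y^r$ lies in $V$.

All three faces are annihilated, and we obtain
\[
\lambda P^{(Q)}(xh_{i-1}^2+x'h_i)=d\,\lambda P^{(Q)}z.
\]
The cochain $\lambda P^{(Q)}z$ has level at most $k$ by Lemma
\ref{lem:level}(1). It remains to compute the left side.

Along a horizontal step, the pure multiples of $u$ cancel from the change
in $\xi_1$. All of the remaining coefficients have degree at least $1/2$.
So the values of $h_{i-1}$ and $h_i$ on a horizontal step have
coefficients of degree at least $Q/4>t$, and they cannot contribute. For
$x'h_i$, the last step must then be vertical. It gives the factor
$(Yg_s^\dagger)^Q$, and $\lambda$ annihilates all multiples of $Y^Q$. For
$xh_{i-1}^2$, the last two steps must be vertical. They give
\[
x(g_0,\ldots,g_s)\,(Xg_s^\dagger)^{Q/2}(Yg_s^\dagger)^{Q/2},
\]
in which the coefficient of $u^Q$ is $(XY)^{2L}x$. Hence the left side is
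$x$, and $x=0$ in $H(k)$.

Now $x'h_i=0$ and $t<Q/2$, so $x'=0$ by part (1).
\end{proof}

\section{The subalgebra generated by the $h_i$}
\label{sctn:basis}

Theorem \ref{thm:main} is the combination of the next three statements.
The first is classical.

\begin{lemma}
\label{lem:relations}
The relations \textup{(R1)--(R6)} hold in $\Ext$.
\end{lemma}

\begin{proof}
The relations (R1)--(R3) are in \cite{A1}. They imply that $h_i^4=0$ for
$i \geq 1$. The total squaring operation $\Sq$ is a ring homomorphism,
and $\Sq h_i=h_{i+1}+h_i^2$ \cite{Ma}.

In filtration $2^{k+1}+2$, the component of
$\Sq(h_i^{2^k}h_{i+k+2}^2)$ is $h_i^{2^{k+1}}h_{i+k+3}^2$. Starting from
(R3), this gives (R4) and (R6). In filtration $5$, the component of
$\Sq(h_0^2h_2+h_1^3)$ is $h_0^4h_3$. For $k \geq 2$, the component of
$\Sq(h_0^{2^k}h_{k+1})$ in filtration $2^{k+1}+1$ is
$h_0^{2^{k+1}}h_{k+2}$. This gives (R5).
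\end{proof}

\begin{lemma}
\label{lem:span}
Modulo \textup{(R1)--(R6)}, every monomial is zero or is equal to an
admissible monomial.
\end{lemma}

\begin{proof}
Replace $h_i^2h_{i+2}$ by $h_{i+1}^3$ as long as possible. This process
stops, because each replacement lowers the sum of the numbers $4^j$ over
all factors $h_j$. Suppose that the resulting monomial is non-zero modulo
the relations. Then each $h_i$ with $i \geq 1$ has exponent at most $3$.

Let $j<i$ be consecutive subscripts in the monomial, with exponents $c$
and $e$. We claim that $c<2^{i-j-e}$.

If $e=1$, then $i-j \geq 2$ by (R1). When $i-j=2$, we have $c=1$ because
no replacement is possible. When $i-j \geq 3$, the claim follows from
$c \leq 3$ if $j>0$, and from (R5) if $j=0$.

If $e=2$, then $i-j \geq 3$ by (R1) and (R3). When $i-j=3$, we have $c=1$
by (R4). When $i-j \geq 4$, the claim follows from $c \leq 3$ if $j>0$,
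and from (R6) if $j=0$.

If $e=3$, then again $i-j \geq 3$. Write $h_i^3=h_{i-1}^2h_{i+1}$, and
apply the argument for $e=2$ to $h_j^ch_{i-1}^2$.

By induction, the part of the monomial with subscripts at most $j$ is
admissible and has degree less than $(c+1)2^j \leq 2^{i-e}$. So its
product with $h_i^e$ is admissible and has degree less than $(e+1)2^i$.
\end{proof}

\begin{prop}
\label{prop:independent}
The admissible monomials are linearly independent in $\Ext$.
\end{prop}

\begin{proof}
Fix $a \geq 0$. Let $M_a$ be the set of monomials $y$ in $h_1,h_2,\ldots$
such that $h_0^ay$ is admissible. We show by induction on degree that
$M_a$ is linearly independent in $H(2a)$. In degree $0$, the element $1$
is non-zero because there are no coboundaries in filtration $0$.

Consider a degree $N$ with $2^n \leq N<2^{n+1}$. An element of $M_a$ of
degree $N$ has the form $yh_i^e$, where $y$ belongs to $M_a$ and its
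degree $t$ satisfies
\[
2t+2a<2^{i-e+1}.
\]
If $N \geq 3 \cdot 2^{n-1}$, then $h_i^e$ must be $h_{n-1}^3$. Otherwise,
it is $h_n$ or $h_{n-1}^2$. So a linear relation in degree $N$ has one of
the forms
\[
xh_{n-1}^3=0, \qquad xh_n=0, \qquad xh_{n-1}^2+x'h_n=0.
\]
Here $x$ and $x'$ are sums of distinct elements of $M_a$ of lower degree,
and the sum $x$ is not empty. We get $x=0$ in $H(2a)$ from Corollary
\ref{cor:powers} in the first two cases, and from Theorem
\ref{thm:local}(2) in the third. This contradicts the induction
hypothesis.

Now suppose that a non-empty homogeneous sum of distinct admissible
monomials is zero in $\Ext$. Write it as $\sum_{b \leq a}y_bh_0^b$, where
$a$ is the largest exponent of $h_0$ that occurs. Then $y_a$ is a
non-empty sum of distinct elements of $M_a$. It is zero in $H(2a)$ by
Proposition \ref{prop:h0}, which is a contradiction.
\end{proof}

\subsection{The motivic case}

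Let $\Ext_\C$ be the cohomology of the mod $2$ motivic Steenrod algebra
over $\C$. It is an algebra over $\F_2[\tau]$. We need three facts.
\begin{enumerate}
\item
$\Ext_\C[\tau^{-1}] \cong \Ext \otimes \F_2[\tau^{\pm 1}]$, and the
classes $h_i$ correspond up to powers of $\tau$ (Dugger and Isaksen
\cite{DI}).
\item
$h_0h_1=0$, $h_0^2h_2=\tau h_1^3$, and $h_0h_2^2=0$ \cite{DI}.
\item
There is a ring isomorphism from $\Ext$ onto the part of $\Ext_\C$ in
Chow degree zero, and it takes $h_i$ to $h_{i+1}$ (Isaksen
\cite[Section 2]{I}).
\end{enumerate}
The \emph{shift} of a monomial is obtained by raising every subscript by
one.

\begin{cor}
The $\F_2[\tau]$-subalgebra of $\Ext_\C$ generated by the $h_i$ is the
direct sum of:
\begin{enumerate}
\item
a copy of $\F_2[\tau]$ on each admissible monomial;
\item
a copy of $\F_2[\tau]/\tau$ on the shift of each admissible monomial that
is divisible by $h_0^4$.
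\end{enumerate}
\end{cor}

\begin{proof}
By fact (3) and Lemma \ref{lem:span}, a monomial without $h_0$ is zero or
is equal to the shift of an admissible monomial $m$. This shift is itself
admissible unless $h_0^4$ divides $m$. In that case it is annihilated by
$\tau$, since $\tau h_1^4=h_0^2h_1h_2=0$.

The motivic cobar complex is a cosimplicial commutative $\F_2$-algebra,
so it has squaring operations. They satisfy $\Sq\tau=\tau^2$,
$\Sq h_0=\tau h_1+h_0^2$, and $\Sq h_i=h_{i+1}+h_i^2$ for $i \geq 1$. The
proof of Lemma \ref{lem:relations} then shows that (R1)--(R6) hold,
except for the factor of $\tau$ in fact (2). A non-zero monomial that
contains $h_0$ does not contain $h_1$. The proof of Lemma \ref{lem:span}
reduces it to an admissible monomial, or to $\tau$ times a monomial
without $h_0$. So the listed elements span.

The elements in (1) are independent after inverting $\tau$, by fact (1)
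and Proposition \ref{prop:independent}. The elements in (2) are
independent over $\F_2$, by fact (3) and the same proposition.
\end{proof}

\section{Table of $h_0$-towers}
\label{sctn:table}

Let $y \neq 1$ be an admissible monomial without $h_0$. Let $i$ be its
lowest subscript, and let $e$ be the exponent of $h_i$. By Theorem
\ref{thm:main}, the number of non-zero elements in the sequence
$y, h_0y, h_0^2y, \ldots$ in $\Ext$ depends only on $h_i^e$.

\begin{center}
\begin{tabular}{lll}
\multicolumn{3}{c}{Table 1: Heights of $h_0$-towers} \\
\hline
lowest factor & range & height \\
\hline
$h_1$, $h_1^2$, $h_1^3$, $h_2^3$ & & $1$ \\
$h_2$ & & $3$ \\
$h_i$ & $i \geq 3$ & $2^{i-1}$ \\
$h_i^2$ & $i \geq 2$ & $2^{i-2}$ \\
$h_i^3$ & $i \geq 3$ & $2^{i-3}$ \\
\hline
\end{tabular}
\end{center}

\end{document}
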